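# The critical probability of $r$-neighbour bootstrap percolation on the hypercube and on grids of every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every fixed $r\ge2$ the critical probability of $r$-neighbour bootstrap percolation on the $d$-dimensional hypercube is $\exp(-\Theta(d^{1/2^{r-1}}))$. This was conjectured by Balogh, Bollobás and Morris in 2010 and was open for every $r\ge3$. More generally, we determine $\log(1/p_c)$, up to a factor depending only on $r$, for all grids $[n]^d$ and all Hamming graphs $K_q^d$ with $d\ge r$, with no restriction on $n$ or $q$. The main step is a deterministic theorem that encloses any set of vertices in a chain of bootstrap-closed sets with small layers. It rests on an isoperimetric inequality for spaces of polynomials.

## 1. Introduction

In $r$-neighbour bootstrap percolation on a graph $G$, a set $A$ of vertices (the *seeds*) is initially infected, and any vertex with at least $r$ infected neighbours becomes infected. Write $[A]_r$ for the set of eventually infected vertices. For finite $G$, let $A$ contain each vertex independently with probability $p$, and define
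$$p_c(G,r)=\inf\{p:\ \mathbb P([A]_r=V(G))\ge 1/2\}.$$

The basic problem is to find how many random seeds are needed to infect the graph. Janson, Łuczak, Turova and Vallier [17] solved it for the binomial random graph, and Kang, Koch and Makai [18] for the binomial random hypergraph. In those models the number of infected vertices follows a deterministic recursion. On lattices and product graphs, percolation is instead triggered by rare local configurations, and a lower bound on $p_c$ has to exclude all of them.

### Previous results

For fixed $d\ge r\ge2$ and $n\to\infty$,
$$p_c([n]^d,r)=\Theta\big((\log_{(r-1)}n)^{-(d-r+1)}\big),$$
where $\log_{(j)}$ is the $j$-fold iterated logarithm. This is due to Aizenman and Lebowitz [1], Cerf and Cirillo [9], and Cerf and Manzo [10]. The sharp constants were found by Holroyd [16], by Balogh, Bollobás and Morris [4], and by Balogh, Bollobás, Duminil-Copin and Morris [3].

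For fixed $r$ and $d\to\infty$, only $r=2$ has been understood. Let $Q_d=[2]^d$. Balogh and Bollobás [2] proved $p_c(Q_d,2)=\Theta(d^{-2}2^{-2\sqrt d})$. Balogh, Bollobás and Morris [6] found the sharp threshold on $[n]^d$ for $r=2$ and $d\gg\log n$. Kang, Missethan and Schmid [19] proved $p_c(K_q^d,2)=\Theta(d^{-2}q^{-2\sqrt d+1})$ for $q\le 2^{\sqrt d}$. Here $K_q^d$ is the Hamming graph on $[q]^d$, in which two vertices are adjacent if they differ in exactly one coordinate.

Balogh, Bollobás and Morris [6, Conjecture 6.3] conjectured that, for each fixed $r$,
$$p_c(Q_d,r)=\exp\big(-\Theta(d^{1/2^{r-1}})\big).$$
The conjecture is repeated in [3]. Both papers name the determination of $p_c([n]^d,r)$ for arbitrary $n,d,r$ as the wider goal.

The related extremal problem, to find the asymptotic size of the smallest percolating set in $Q_d$, was solved by Morrison and Noel [21]. Hambardzumyan, Hatami and Qian [14] gave a proof using polynomials. The probabilistic problem remained open: [19] reports no progress on the conjecture, even for $r=3$, and asks for $p_c(K_q^d,3)$ as its Problem 7.3. To my knowledge, the best lower bound for $r\ge3$ on the scale of the conjecture was the one inherited from $r=2$, namely $\exp(-O(\sqrt d))$.

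Thresholds $r$ that grow with $d$ are studied in [5, 20, 24], and Hamming graphs of fixed dimension in [12, 23].

### New results

Throughout, $r\ge2$ is fixed and logarithms are natural. Implicit constants depend only on $r$ unless stated otherwise.

**Theorem 1.** *For all $d\ge r$, we have $p_c(Q_d,r)=\exp(-\Theta(d^{1/2^{r-1}}))$.*

This is a special case of each of the next two theorems. Put
$$F(y)=d\log\Big(1+\frac{\sqrt y}{d}\Big),\qquad \Lambda_r(n,d)=F^{(r-1)}(d\log n),$$
where $F^{(r-1)}$ is the $(r-1)$-fold iterate of $F$.

**Theorem 2.** *Uniformly over all $n\ge2$ and $d\ge r$,*
$$p_c([n]^d,r)=\exp\big(-\Theta(\Lambda_r(n,d))\big).$$

Since $(\log 2)\sqrt y\le F(y)\le\sqrt y$ for $y\le d^2$, we have
$$\Lambda_r(n,d)=\Theta\big((d\log n)^{1/2^{r-1}}\big)\qquad\text{when }\log n\le d.\tag{1}$$
For fixed $d$ and large $n$, $\Lambda_r(n,d)$ has order $\log_{(r)}n$. So the iterated square root in the conjecture and the iterated logarithm of Cerf and Manzo are the two ends of one formula. The theorem also covers every regime in between. For example, $\log(1/p_c([n]^d,3))=\Theta(\sqrt{d\log\log n})$ when $d^2\le\log n\le e^d$.

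**Theorem 3.** *Uniformly over all $q\ge2$ and $d\ge r$,*
$$p_c(K_q^d,r)=q^{-\Theta(d^{1/2^{r-1}})}.$$

The process in Theorem 3 is the hypergraph process of [18], run on the $q$-uniform hypergraph of axis-parallel lines in $[q]^d$.

**Corollary 4.** *Let $G$ be a Cartesian product of $d\ge r$ connected graphs, each with between $2$ and $q$ vertices. Then $p_c(G,r)=\exp(-\Theta(d^{1/2^{r-1}}))$, with constants depending only on $r$ and $q$.*

We do not determine the constants in the exponents. In the ranges covered by the sharp results quoted above, those results are more precise than ours.

### Outline

The new part of the argument is the lower bound on $p_c$. Call a set $X$ of vertices **$j$-stable** if every vertex outside $X$ has at most $j$ neighbours in $X$. Then $[A]_r$ is contained in every $(r-1)$-stable set that contains $A$. The $1$-stable subsets of $Q_d$ are unions of well-separated subcubes, and this underlies the results for $r=2$. No such description is available for larger $r$.

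Instead, we enclose a set of seeds in a chain $X_1\subseteq\dots\subseteq X_s$ in which $X_j$ is $j$-stable. On the hypercube, for fewer than $\ell^{2^s-1}$ seeds, the layers of the chain have sizes
$$e^{O(\ell)},\ e^{O(\ell^2)},\ e^{O(\ell^4)},\ \dots,\ e^{O(\ell^{2^{s-1}})},$$
from the outside in (Sections 2–4). A vertex outside the chain with many neighbours in it must touch one of the small outer layers.

We then merge sets of seeds whose chains come close (Section 5). Each merged set can be described, up to translation, with $O(\ell)$ bits per seed, so a union bound applies when $p\le e^{-C\ell}$. Section 6 chooses the parameters, and Section 7 proves the matching upper bounds.

## 2. Polynomials on the Hamming graph

In Sections 2–4 we work in $K_q^N$, with vertex set $\Omega=[q]^N$. None of the bounds depends on $N$.

Following Hambardzumyan, Hatami and Qian [14], we attach a univariate polynomial to each vertex so that the polynomials at the two ends of an edge agree at a point determined by that edge. See [8] for this method on Hamming graphs, and [7] for an earlier use of linear algebra in bootstrap percolation.

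Let $\mathcal R$ be the real algebra of functions $f:\Omega\to\mathbb R[t]$, with pointwise operations. We say that $f$ *vanishes* at $x$ if $f(x)$ is the zero polynomial. For $i\in[N]$ and $a\in[q]$ put $\varphi_{i,a}=a(t-2qi-a)$, so that
$$\varphi_{i,a}-\varphi_{i,a'}=(a-a')(t-2qi-a-a').\tag{2}$$
Define $y_i\in\mathcal R$ by $y_i(x)=\varphi_{i,x_i}$, and let
$$\mathcal L=\operatorname{span}_{\mathbb R}\{1,t,y_1,\dots,y_N\}.$$
For a subspace $U\subseteq\mathcal R$, let $U\mathcal L$ be the span of the products $fg$ with $f\in U$ and $g\in\mathcal L$. Put $P_1=\mathcal L$ and $P_j=P_{j-1}\mathcal L$. All subspaces below are real and finite-dimensional.

**Lemma 5.** *If $f\in P_j$ vanishes at $j+1$ neighbours of $x$, then it vanishes at $x$.*

*Proof.* Let $x'$ differ from $x$ only in coordinate $i$. By (2), the polynomials $g(x)$ and $g(x')$ agree at $t=2qi+x_i+x_i'$ for every $g\in\mathcal L$. Hence so do $f(x)$ and $f(x')$. Distinct neighbours of $x$ give distinct values of $t$. So $f(x)$ has $j+1$ roots, while its degree is at most $j$. ∎

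**Lemma 6.** *Let $V\subseteq\Omega$ with $|V|\ge2$. There are $g\in\mathcal L$ and a partition $V=V_0\cup V_1$ such that $g$ vanishes at every point of $V_0$ and at no point of $V_1$, and*
$$|V|/(2q)\le|V_0|\le|V|/2.$$

*Proof.* Put $W_0=V$. Given $W_{i-1}$, let $a_i$ be a most frequent value of $x_i$ on $W_{i-1}$, and put $W_i=\{x\in W_{i-1}:x_i=a_i\}$. Then $|W_i|\ge|W_{i-1}|/q$ and $|W_N|=1$. Take the first $k$ with $|W_k|\le|V|/2$, and let $V_0=W_k$. This set has the required size.

Every function $g=\sum_{i\le k}c_i(y_i-\varphi_{i,a_i})$ lies in $\mathcal L$ and vanishes on $V_0$. For each $x\in V\setminus V_0$, the vectors $c\in\mathbb R^k$ with $g(x)=0$ form a proper subspace, by (2). Choose $c$ outside these finitely many subspaces. ∎

## 3. An isoperimetric inequality for subspaces

For a subspace $U\subseteq\mathcal R$, let $\operatorname{supp}U$ be the set of points at which some element of $U$ does not vanish. For $W\subseteq\Omega$ put
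$$U_W=\{\mathbf 1_Wf:f\in U\},\qquad U^W=\{f\in U: f\text{ vanishes on }W\}.$$
These are the image and the kernel of restriction to $W$, so $\dim U=\dim U_W+\dim U^W$. Since $(U\mathcal L)_W=U_W\mathcal L$, we also have
$$\dim U\mathcal L=\dim U_W\mathcal L+\dim(U\mathcal L)^W,\qquad (U\mathcal L)^W\supseteq U^W\mathcal L.\tag{3}$$

Call $U$ **$\mu$-spread** if $|\operatorname{supp}U'|\ge\mu\dim U'$ for every subspace $U'\subseteq U$. Subspaces of a $\mu$-spread space are $\mu$-spread.

**Lemma 7.** *Let $\mu>0$ and $\varnothing\ne V\subseteq\operatorname{supp}U$, and suppose $|V|\ge\mu\dim U_V$. Then $U_W$ is $\mu$-spread for some nonempty $W\subseteq V$.*

*Proof.* Choose $W\subseteq V$ maximizing $|W|-\mu\dim U_W$. The value at $V$ is at least the value at $\varnothing$, so we may take $W$ nonempty. If a subspace $U'\subseteq U_W$ has support $S$, then $\dim U_{W\setminus S}\le\dim U_W-\dim U'$. By maximality,
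$$|S|\ge\mu(\dim U_W-\dim U_{W\setminus S})\ge\mu\dim U'.\qquad∎$$

The next proposition shows that a spread space of small dimension grows a lot when multiplied by $\mathcal L$. It is an analogue of Harper's vertex-isoperimetric inequality [15]. The induction is modelled on Frankl's proof [11] of the Kruskal–Katona theorem.

**Proposition 8.** *Let $0<\varepsilon\le1/4$ and $\sigma\ge1$, and put $\beta=4\varepsilon\sigma/\log(4\sigma)$. Let $m$ be an integer with $0\le\varepsilon m\le\sigma$. If $U$ is $(2q)^m$-spread and has dimension $D$, then*
$$\dim U\mathcal L\ \ge\ \Psi(m,D):=\varepsilon mD-\beta D\log D,$$
*where $0\log0=0$.*

*Proof.* We use induction on the size of $V=\operatorname{supp}U$, for all $m$ simultaneously. The claim is trivial if $m=0$ or $D=0$. Otherwise put $\mu=(2q)^m$. Then $|V|\ge\mu D\ge2$, so we can take $g,V_0,V_1$ from Lemma 6. If $\varnothing\ne W\subsetneq V$, then both $U_W$ and $U^W$ have smaller support than $U$, and $U^W$ is $\mu$-spread.

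*Case 1: $\dim U_{V_1}\le D/2$.* Then $|V_1|\ge\mu D/2\ge\mu\dim U_{V_1}$. By Lemma 7, $U_W$ is $\mu$-spread for some nonempty $W\subseteq V_1$. By (3) and induction,
$$\dim U\mathcal L\ge\Psi(m,\dim U_W)+\Psi(m,\dim U^W)\ge\Psi(m,D).$$

*Case 2: $\dim U_{V_1}>D/2$.* We have $|V_0|\ge(2q)^{m-1}D$. By Lemma 7, $U_W$ is $(2q)^{m-1}$-spread for some nonempty $W\subseteq V_0$. Write $\dim U^W=zD$, where $0\le z<1$.

The space $gU$ lies in $(U\mathcal L)^W$. Since $\mathbb R[t]$ has no zero divisors, the kernel of $f\mapsto gf$ on $U$ is $U^{V_1}$. Thus $\dim gU=\dim U_{V_1}>D/2$. By (3) and induction,
$$\dim U\mathcal L\ge\Psi(m-1,(1-z)D)+\max\{D/2,\ \Psi(m,zD)\}.\tag{4}$$

Put $\delta=1/(4\sigma)$. If $z\le\delta$, then
$$\Psi(m-1,(1-z)D)\ge\Psi(m,D)-\varepsilon D-\varepsilon mzD\ge\Psi(m,D)-D/2,$$
and the first term of the maximum in (4) suffices.

If $z>\delta$, let $h(z)=-z\log z-(1-z)\log(1-z)$. Since $h$ is concave and $h(1)=0$,
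$$h(z)\ge(1-z)h(\delta)\ge(1-z)\,\delta\log(1/\delta)=(1-z)\varepsilon/\beta.$$
The second term of the maximum now suffices, because
$$\Psi(m-1,(1-z)D)+\Psi(m,zD)=\Psi(m,D)+D\big(\beta h(z)-\varepsilon(1-z)\big).\qquad∎$$

**Corollary 9.** *Let $\lambda,\kappa$ be positive integers. Suppose that $\dim U\le\lambda^\kappa$, and that $\dim U_W\mathcal L\le\lambda\dim U_W$ for every $W\subseteq\operatorname{supp}U$. Then $|\operatorname{supp}U|\le q^{33\kappa\lambda}$.*

*Proof.* Put $m=16\kappa\lambda$. Then $(2q)^m\dim U\le q^{32\kappa\lambda}\lambda^\kappa\le q^{33\kappa\lambda}$. If the conclusion fails, Lemma 7 gives a nonempty $W\subseteq\operatorname{supp}U$ such that $U_W$ is $(2q)^m$-spread. Proposition 8 with $\varepsilon=1/(8\kappa)$ and $\sigma=2\lambda$ then gives
$$\frac{\dim U_W\mathcal L}{\dim U_W}\ge2\lambda-\frac{\lambda}{\kappa\log(8\lambda)}\log(\lambda^\kappa)>\lambda,$$
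a contradiction. ∎

## 4. Hulls

Let $B$ be a finite set of vertices in a graph. An **$s$-hull** of $B$ is a chain of finite sets
$$\varnothing=X_0\subseteq X_1\subseteq\dots\subseteq X_s$$
such that $B\subseteq X_s$ and each $X_j$ is $j$-stable. For $1\le a\le s$, its **$a$-th layer** is $X_{s-a+1}\setminus X_{s-a}$. Layers are thus numbered from the outside in, and the $s$-th layer is $X_1$.

**Theorem 10.** *Let $s,\kappa,\lambda_1,\dots,\lambda_{s-1}$ be positive integers. Let $B\subseteq[q]^N$ satisfy $(s+1)|B|\le\lambda_a^\kappa$ for all $a<s$. Then $B$ has an $s$-hull in $K_q^N$ such that:*

1. *for each $a<s$, the $a$-th layer has at most $q^{33\kappa\lambda_a}$ vertices;*
2. *there is a set $I$ of at most $(s+1)|B|/(\lambda_1\cdots\lambda_{s-1})$ coordinates such that projection onto $I$ is injective on $X_1$.*

*Proof.* For $X,Y\subseteq\Omega$ define
$$\rho_j(Y\mid X)=\dim\big((P_j)^X\big)_Y=\dim(P_j)_{X\cup Y}-\dim(P_j)_X.$$
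The first expression shows that $\rho_j(Y\mid X)$ cannot increase when $X$ grows. The second gives the chain rule
$$\rho_j(Y\cup W\mid X)=\rho_j(W\mid X)+\rho_j(Y\mid X\cup W).$$
Also $\rho_j(Y\mid X)\le(j+1)|Y|$, because the values of elements of $P_j$ have degree at most $j$.

Put $w_j=\lambda_1\cdots\lambda_{s-j}$, so $w_s=1$. Among all chains $\varnothing=X_0\subseteq X_1\subseteq\dots\subseteq X_s\subseteq\Omega$ with $B\subseteq X_s$, choose one minimizing
$$\Phi=\sum_{j=1}^sw_j\,\rho_j(X_j\mid X_{j-1}),$$
and, subject to this, maximizing $\sum_j|X_j|$. Comparison with the chain $\varnothing,\dots,\varnothing,B$ gives
$$\Phi\le(s+1)|B|.\tag{5}$$

*Stability.* We claim that for $1\le j\le s$,
$$\operatorname{supp}(P_j)^{X_j}=\Omega\setminus X_j.\tag{6}$$
Suppose instead that $x\notin X_j$, and that every $f\in P_j$ vanishing on $X_j$ also vanishes at $x$. Add $x$ to each of $X_j,\dots,X_s$. The terms of $\Phi$ with index at most $j$ do not change. For $k>j$,
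$$\rho_k(X_k\cup\{x\}\mid X_{k-1}\cup\{x\})=\rho_k(X_k\mid X_{k-1}\cup\{x\})\le\rho_k(X_k\mid X_{k-1}).$$
So $\Phi$ does not increase while $\sum_j|X_j|$ does, a contradiction. This proves (6).

By (6) and Lemma 5, $X_j$ is $j$-stable. The chain is therefore an $s$-hull.

*Proof of 1.* Let $a<s$ and put $j=s-a+1\ge2$, so that $w_{j-1}=\lambda_aw_j$. Let
$$V=X_j\setminus X_{j-1},\qquad U=\big((P_{j-1})^{X_{j-1}}\big)_V.$$
By (6), $\operatorname{supp}U=V$. For $W\subseteq V$ we have
$$\dim U_W=\rho_{j-1}(W\mid X_{j-1}),\qquad \dim U_W\mathcal L\le\rho_j(W\mid X_{j-1}).$$

Replacing $X_{j-1}$ by $X_{j-1}\cup W$ gives another admissible chain. By the chain rule, this changes $\Phi$ by
$$w_{j-1}\,\rho_{j-1}(W\mid X_{j-1})-w_j\,\rho_j(W\mid X_{j-1}).$$
The change is nonnegative, so $\dim U_W\mathcal L\le\lambda_a\dim U_W$. Moreover, by (5),
$$\dim U\le\dim U\mathcal L\le\rho_j(X_j\mid X_{j-1})\le\Phi\le\lambda_a^\kappa.$$
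Corollary 9 gives $|V|\le q^{33\kappa\lambda_a}$.

*Proof of 2.* Choose $I$ so that the restrictions to $X_1$ of the $y_i$ with $i\in I$ form a basis for the span of the restrictions of $y_1,\dots,y_N$. Then $|I|\le\rho_1(X_1\mid\varnothing)\le\Phi/w_1$, and (5) gives the stated bound. If $x,x'\in X_1$ agree on $I$, then $y_i(x)=y_i(x')$ for all $i\in[N]$, and so $x=x'$. ∎

**Corollary 11.** *Let $B\subseteq\mathbb Z^d$ be finite and satisfy the numerical hypotheses of Theorem 10. Then $B$ has an $s$-hull in $\mathbb Z^d$ whose $a$-th layer has at most $2^{33\kappa\lambda_a}$ vertices for each $a<s$, and in which*
$$|X_1|\le\Big(1+\frac{(s+1)|B|}{d\,\lambda_1\cdots\lambda_{s-1}}\Big)^d.$$

*Proof.* After a translation, $B\subseteq[m]^d$ for some $m$. The map
$$x\mapsto(\mathbf 1[x_i\ge c])_{i\in[d],\,c\in[m]}$$
from $[m]^d$ to $K_2^{md}$ is injective and sends edges to edges. Apply Theorem 10 to the image of $B$, and take preimages.

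For $j\ge1$, the preimage of a $j$-stable set is $j$-stable in $[m]^d$. It is also $j$-stable in $\mathbb Z^d$, since a vertex outside the box has at most one neighbour in the box. The layers do not get larger. Finally, if $I$ contains $k_i$ coordinates of the form $(i,c)$, then projection onto $I$ takes at most $\prod_i(k_i+1)\le(1+|I|/d)^d$ values on the image of the box. ∎

## 5. Merging hulls

Let $G$ be either $\mathbb Z^d$ or $K_q^d$. In the second case, identify the vertex set with the group $(\mathbb Z/q\mathbb Z)^d$. In both cases translations are automorphisms of $G$. Let $\Delta$ be the degree of $G$. For an $s$-hull and $1\le a\le s$, let
$$Z_a=X_s\setminus X_{s-a}$$
be the union of its first $a$ layers.

The next argument extends the rectangles process [1, 16]. It is also related to multi-scale covers in which each scale supplies at most one infected neighbour, as in Koval and Peres [20]. Here a single hull may supply several neighbours, but it then uses up the same number of scales.

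**Proposition 12.** *Let $S\subseteq V(G)$ be finite. Let $1=T_1<T_2<\dots<T_r$ and $L\ge\max\{1,\log(\Delta+1)\}$ be real numbers with $LT_r\ge\log|S|$. Suppose that:*

> **(H)** *For $1\le s\le r-1$, every $B\subseteq V(G)$ with $T_s\le|B|<T_{s+1}$ has an $s$-hull with $|Z_a|\le e^{LT_a}$ for all $a\le s$.*

*Let $A$ contain each vertex of $S$ independently with probability $p\le e^{-(5r+3)L}$. Then $\mathbb P(v\in[A]_r)\le e^{-L}$ for every vertex $v$, where the process runs in $G$.*

*Proof.* By a *tuple* we mean a nonempty finite sequence of distinct vertices. A tuple $B$ has *height* $s$ if $T_s\le|B|<T_{s+1}$.

For every tuple of length less than $T_r$, fix a hull as in (H), in such a way that translating the tuple translates the hull. To do this, choose hulls for the tuples with first entry $0$ and translate them. Write $X(B)$ for the largest set in the hull of $B$, and $Z_a(B)$ for the union of its first $a$ layers.

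For $1\le a\le r-1$, call two disjoint tuples $B,B'$ **$a$-linked** if both have length in $[T_a,T_r)$, and some vertex of $Z_a(B)$ is within distance $2$ of some vertex of $Z_a(B')$. Define **clusters** recursively. A single vertex is a cluster, and the concatenation of two clusters that are $a$-linked for some $a$ is a cluster. These definitions do not depend on $A$.

*Step 1: there are at most $e^{5rLk}$ clusters of length $k$, up to translation.*

Record one construction of the cluster as a plane binary tree with $k$ leaves, labelling each internal node with the value of $a$ used there. There are at most $(4r)^k$ such labelled trees.

Fix the labelled tree and work upwards from the leaves. At a node labelled $a$, suppose the two children $B,B'$ are known up to translation. The number of relative positions in which they are $a$-linked is at most
$$|Z_a(B)|\,|Z_a(B')|\,(\Delta+1)^2\le e^{4LT_a}.$$

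In a binary tree with $k$ leaves, the number of nodes both of whose subtrees have at least $T$ leaves is at most $\max\{0,k/T-1\}$, by induction on $k$. So at most $k/T_a$ nodes have label $a$. The number of clusters up to translation is therefore at most
$$(4r)^k\prod_{a=1}^{r-1}\big(e^{4LT_a}\big)^{k/T_a}=(4r)^ke^{4(r-1)Lk}\le e^{5rLk}.$$

*Step 2: if $A$ contains no cluster of length at least $T_r$, then $[A]_r$ is covered by the sets $X(B)$, where $B$ ranges over the clusters contained in $A$.*

Partition $A$ into single vertices. As long as two parts are $a$-linked for some $a$, replace them by their concatenation. This ends with a partition $\mathcal B$ of $A$ into clusters of length less than $T_r$, no two of which are linked. The set $Y=\bigcup_{B\in\mathcal B}X(B)$ contains $A$, so it suffices to show that $Y$ is $(r-1)$-stable.

Let $u\notin Y$. For $B\in\mathcal B$ of height $s$, let $\nu(B)$ be the number of neighbours of $u$ in $X(B)$, and let
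$$J(B)=\{a\in[s]: u\text{ has a neighbour in }Z_a(B)\}.$$
Since $X(B)$ is $s$-stable, $\nu(B)\le s$. If $s-\nu(B)<a\le s$, then $u$ has at most $s-a<\nu(B)$ neighbours in the set $X_{s-a}$ of this hull, so $a\in J(B)$. Hence $|J(B)|\ge\nu(B)$.

If $a\in J(B)\cap J(B')$ for distinct $B,B'\in\mathcal B$, then $B$ and $B'$ are $a$-linked, which is impossible. So the sets $J(B)$ are pairwise disjoint subsets of $[r-1]$. It follows that $u$ has at most $\sum_B\nu(B)\le r-1$ neighbours in $Y$, as required.

*Step 3: the union bound.*

Call a cluster $B$ *bad* if either $|B|\ge T_r$ and $B\subseteq S$, or $|B|<T_r$ and $v\in X(B)$. By Step 2, if $v\in[A]_r$ then $A$ contains a bad cluster.

A cluster of length $k$ has at most $e^{Lk}$ bad translates. Indeed, if $k\ge T_r$, the number is at most $|S|\le e^{LT_r}$. If the cluster has height $s\le r-1$, the number is $|X(B)|=|Z_s(B)|\le e^{LT_s}$. By Step 1,
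$$\mathbb P(v\in[A]_r)\le\sum_{k\ge1}e^{(5r+1)Lk}p^k\le\sum_{k\ge1}e^{-2Lk}\le e^{-L}.\qquad∎$$

Passing to a subgraph can only shrink the infected set, and $e^{-L}<1/2$. So under the hypotheses of Proposition 12, every nonempty subgraph $G'$ of $G[S]$ satisfies
$$p_c(G',r)\ge e^{-(5r+3)L}.\tag{7}$$

## 6. The lower bounds

In this section $\kappa=r+2^{r+1}$.

### Hamming graphs and the hypercube

Let $G=K_q^d$ and $S=V(G)$. Put
$$\ell=\lceil d^{1/2^{r-1}}\rceil\ge2,\qquad M_a=\ell^{2^{a-1}},\qquad T_a=M_a/\ell=M_1\cdots M_{a-1}.$$
Let $T_s\le|B|<T_{s+1}$, where $s\le r-1$. Then $(s+1)|B|\le rT_r\le\ell^\kappa$, so Theorem 10 applies with $\lambda_a=M_a$.

For $a<s$, the $a$-th layer has at most $q^{33\kappa M_a}$ vertices. The $s$-th layer has at most $q^{|I|}$ vertices, where $|I|\le rT_{s+1}/T_s=rM_s$. Thus $\log|Z_a|\le O(M_a\log q)$ for all $a\le s$.

So (H) holds with $L=C\ell\log q$, for a large constant $C=C(r)$. We also have $L\ge\log(qd)\ge\log(\Delta+1)$ and $LT_r=CM_r\log q\ge d\log q$. By (7),
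$$p_c(K_q^d,r)\ge q^{-O(d^{1/2^{r-1}})}.$$
This is the lower bound in Theorems 1 and 3. It also gives the lower bound in Corollary 4, since the graph there is a subgraph of $K_q^d$.

### Grids

Let $G=\mathbb Z^d$ and $S=[n]^d$. The inverse of $F$ is
$$E(x)=d^2(e^{x/d}-1)^2\ge x^2.\tag{8}$$
Put
$$\ell=\max\{2,\ d^{1/2^{r-1}},\ \Lambda_r(n,d)\},\qquad M_1=\ell,\qquad M_{a+1}=E(M_a),\qquad T_a=M_a/\ell.$$
Since $\Lambda_r(n,d)\ge\Lambda_r(2,d)$, (1) gives $\ell=O(\Lambda_r(n,d))$. Also $M_r\ge d\log n$ and $\log(\Delta+1)=O(\ell)$. By (7), it therefore suffices to verify (H) with $L=C\ell$ for a large constant $C$.

Let $T_s\le|B|<T_{s+1}$, where $s\le r-1$. We need an $s$-hull whose $a$-th layer has at most $e^{O(M_a)}$ vertices for each $a\le s$. Write $u=M_s/d$, so that $M_{s+1}=d^2(e^u-1)^2$.

*Case 1: $e^u\ge d$.* Apply Corollary 11 with $s$ replaced by $1$. Since $2|B|\le M_{s+1}$, we obtain a $1$-stable set $X\supseteq B$ with
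$$|X|\le\big(1+d(e^u-1)^2\big)^d\le\big(1+e^u(e^u-1)^2\big)^d\le e^{3ud}=e^{3M_s}.$$
Take $X_1=\dots=X_s=X$. All layers other than the $s$-th are empty.

*Case 2: $e^u<d$.* Now $M_{s+1}\le d^4\le\ell^{2^{r+1}}$, so $(s+1)|B|\le\ell^\kappa$. Apply Corollary 11 with $\lambda_a=\lceil M_a\rceil$. The layers with $a<s$ have the required size, and it remains to bound $|X_1|$.

For $a<s$ we have $M_a^2\le M_s<d\log d$, so $M_a\le d$. Hence $M_{a+1}\le(e-1)^2M_a^2\le3M_a^2$, and
$$T_s=\prod_{a<s}\frac{M_{a+1}}{M_a}\le3^r\lambda_1\cdots\lambda_{s-1}.$$
Put $C_1=r3^r$. Using $e^u-1\le u(e^u+1)$, we get
$$\frac{(s+1)|B|}{d\,\lambda_1\cdots\lambda_{s-1}}\le\frac{C_1T_{s+1}}{d\,T_s}=C_1\frac{(e^u-1)^2}{u}\le C_1(e^{2u}-1).$$
By Bernoulli's inequality, $|X_1|\le(1+C_1(e^{2u}-1))^d\le e^{2C_1M_s}$.

This proves the lower bound in Theorem 2.

## 7. The upper bounds

We use the classical method of growing an infected box one face at a time, which lowers the threshold on the new face by one [1, 10, 22]; see also the survey [13]. The point here is to keep the estimates uniform in all parameters. We treat the two families together.

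* **Grids.** Let $b=e$ and let $E$ be as in (8). An *$s$-brick* is a box in $\mathbb Z^{d-r+s}$ whose side lengths differ by at most one. Side lengths count vertices.
* **Hamming graphs.** Let $b=q$ and $E(x)=x^2$. An *$s$-brick* is any graph $K_q^j$ with $j\ge0$.

In both cases $E(x)\ge x^2$, and $E(Cx)\ge C^2E(x)$ for $C\ge1$. The graph $G$ that we want to infect, $[n]^d$ or $K_q^d$, is an $r$-brick. A subgraph is *$s$-filled* if its own seeds infect all of it under the $s$-neighbour rule.

**Lemma 13.** *For $2\le s\le r$, the $s$-bricks can be listed up to isomorphism as $R_0,R_1,\dots$ so that the following hold.*

1. *$|R_0|=1$ and $|R_j|<|R_{j+1}|\le b|R_j|$.*
2. *For $x\ge1$, at most $E(2rx)/x$ indices $j$ satisfy $|R_j|\le b^x$.*
3. *For $j\le J$, the brick $R_J$ contains at least $|R_J|/|R_j|^2$ disjoint copies of $R_j$. For each of these copies there is a family of disjoint $(s-1)$-bricks in the rest of $R_J$, called faces, with two properties:*
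   * *The family consists of at most $r$ faces for each index $i$ with $j\le i<J$, and each face with index $i$ has at least $|R_i|^{1/2}$ vertices.*
   * *If the copy is infected and all the faces are $(s-1)$-filled, then the $s$-neighbour process infects $R_J$.*

*Proof.* For Hamming graphs let $R_j=K_q^j$. Parts 1 and 2 are immediate, and $R_J$ splits into $q^{J-j}$ copies of $R_j$. Now $R_{i+1}$ consists of $q$ parallel copies of $R_i$. Suppose one of them is infected, and take $\min\{q-1,s-1\}$ of the others as faces. Each vertex of a face has an infected neighbour in the first copy, so an $(s-1)$-filled face becomes infected. Any remaining vertex of $R_{i+1}$ then has $s$ infected neighbours. This proves part 3.

For grids put $m=d-r+s$, so that $\max\{2,d/r\}\le m\le d$. Write $j=m(k-1)+h$ with $0\le h<m$. Let $R_j$ have its first $h$ sides equal to $k+1$ and the others equal to $k$. Part 1 is clear.

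If $k=1$ then $|R_j|=2^j$. If $k\ge2$ then $|R_j|\ge k^m$ and $1+j/m\le k^2$. In either case
$$\log|R_j|\ge\frac m2\log\Big(1+\frac jm\Big)\ge\frac d{2r}\log\Big(1+\frac jd\Big).$$
So $|R_j|\le e^x$ implies $j\le\sqrt{E(2rx)}$. Since $\sqrt{E(2rx)}\ge2x$, the number of such $j$ is at most $2\sqrt{E(2rx)}\le E(2rx)/x$. This is part 2.

For integers $y\ge z\ge1$ we have $\lfloor y/z\rfloor\ge y/z^2$. Applying this to each side gives the required number of disjoint translates of $R_j$ in $R_J$. For $i<J$, any translate of $R_i$ in $R_J$ extends to a translate of $R_{i+1}$ in $R_J$ by lengthening a shortest side, at whichever end has room. The added face is an $(s-1)$-brick with at least $|R_i|^{1-1/m}\ge|R_i|^{1/2}$ vertices, each of which has a neighbour in the old box. This proves part 3. ∎

Given a real number $\ell\ge1$ and a constant $C$, define for the rest of this section
$$p_s=1-(1-b^{-\ell})^{2^{s-1}},\qquad\gamma_s=20^{-s},\qquad M_1=2\ell,\qquad M_s=E(CM_{s-1}).$$
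A $p_s$-random set is the union of two independent $p_{s-1}$-random sets.

**Lemma 14.** *Let $C=C(r)$ be large enough. For $1\le s\le r$, every $s$-brick $R$ satisfies the following at density $p_s$.*

* (a) *$R$ is $s$-filled with probability at least $b^{-M_s}$.*
* (b) *If $|R|\ge b^{M_s}$, then $R$ is $s$-filled with probability at least $1-\exp(-|R|^{\gamma_s})$.*

*Proof.* A $1$-brick is connected, so it is $1$-filled as soon as it contains a seed. This has probability at least $b^{-\ell}$, and fails with probability at most $\exp(-b^{-\ell}|R|)$. Both claims follow for $s=1$.

Let $s\ge2$, assume the claims for $s-1$, and write $M=M_{s-1}$ and $\gamma=\gamma_{s-1}$.

(a) Work at the lower density $p_{s-1}$, and apply Lemma 13(3) with $j=0$. The starting vertex is a seed with probability at least $b^{-M}$. The faces are disjoint from it and from each other, so all the events involved are independent.

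By Lemma 13(2), at most $rE(4rM)/M$ faces have an index $i$ with $|R_i|\le b^{2M}$. Each is $(s-1)$-filled with probability at least $b^{-M}$. Any other face, with index $i$, has at least $\max\{b^M,\sqrt{i+1}\}$ vertices. All those other faces are therefore $(s-1)$-filled with probability at least
$$c=\prod_{i\ge0}\big(1-\exp(-(i+1)^{\gamma/2})\big)^r>0.$$
Since $M_s\ge(C/4r)^2E(4rM)$, for large $C$ we obtain
$$\mathbb P_{p_{s-1}}(R\text{ is }s\text{-filled})\ge c\,b^{-M-rE(4rM)}\ge b^{-M_s/4}.\tag{9}$$
This implies (a).

(b) Let $R=R_J$, and let $j$ be the largest index with $|R_j|\le|R|^{1/4}$. For large $C$ we have $M_s\ge20M$, so $|R_j|\ge|R|^{1/4}/b\ge|R|^{1/5}$.

Expose the seeds as two independent $p_{s-1}$-random sets. There are at least $|R|^{1/2}$ disjoint copies of $R_j$. By (9), the first set $s$-fills each of them with probability at least $|R|^{-1/4}$. So it fills at least one, except with probability at most $\exp(-|R|^{1/4})$.

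Fix such a copy, using only the first set. It has at most $r|R|$ faces, each with at least $|R|^{1/10}\ge b^M$ vertices. Apply the induction hypothesis (b) to these faces, using the second set. The total failure probability is at most
$$\exp(-|R|^{1/4})+r|R|\exp(-|R|^{\gamma/10})\le\exp(-|R|^{\gamma/20}),$$
where the inequality holds because $|R|\ge2^{C^2}$ is large. ∎

**Proof of the upper bounds in Theorems 1–3.** Let $\Lambda=\Lambda_r(n,d)$ for grids and $\Lambda=d^{1/2^{r-1}}$ for Hamming graphs. In both cases $E^{(r-1)}(\Lambda)=\log_b|G|$, and we must show that $p_c(G,r)\le b^{-\Omega(\Lambda)}$.

Put $\ell=\Lambda/(2C^{r-1})$, and suppose first that $\ell\ge2r$. Repeated use of $CE(x)\le E(Cx)$ gives
$$M_r\le E^{(r-1)}(2C^{r-1}\ell)=\log_b|G|.$$
By Lemma 14(b), at density $p_r\le2^{r-1}b^{-\ell}\le b^{-\ell/2}$ we have
$$\mathbb P([A]_r=V(G))\ge1-\exp(-|G|^{\gamma_r})>1/2.\tag{10}$$
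So $p_c(G,r)\le b^{-\ell/2}$, as required.

If $\ell<2r$, then $\Lambda$ is bounded. For grids this leaves finitely many pairs $(n,d)$. Each has $p_c<1$, so they are absorbed into the constant.

For Hamming graphs it leaves finitely many $d$. For each of these, take $p=q^{-1/2}$. With probability tending to $1$ as $q\to\infty$, each of the $q^{d-1}$ lines in a fixed direction contains at least $r$ seeds, and then everything is infected. So $p_c\le q^{-1/2}$ apart from finitely many pairs $(q,d)$, which are again absorbed into the constant. ∎

**Proof of the upper bound in Corollary 4.** Every vertex of $G$ lies in a product of $d$ edges, one from each factor. So $G$ is covered by at most $q^d$ copies of $Q_d$. By (10), for large $d$ there is a density $p=\exp(-\Omega(d^{1/2^{r-1}}))$ at which all these copies are $r$-filled with probability at least $1-q^d\exp(-2^{\gamma_rd})>1/2$. Only finitely many graphs remain, and each has $p_c<1$. ∎

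## 8. Open problems

Two questions remain. First, does $d^{-1/2^{r-1}}\log(1/p_c(Q_d,r))$ converge for $r\ge3$, and if so, to what? For $r=2$ the limit is $2\log2$ [2]. Second, how does $p_c(Q_d,r)$ behave when $r$ grows slowly with $d$? The quantity $d^{1/2^{r-1}}$ falls to $\log d$ when $r$ has order $\log\log d$, which suggests a change of behaviour there.
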